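# Uniqueness for fractional $p$-Laplace equations with arbitrary measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal L$ be an operator of fractional $p$-Laplace type with a measurable kernel. We prove that $\mathcal Lu=\mu$ (for all $p>1$) and $\partial_tu+\mathcal Lu=\mu$ (for $p>2n/(n+s)$) are well posed for every finite signed measure $\mu$, including measures as initial data. In particular, solutions obtained as limits of approximations are unique. The main tool is a Kato inequality for distributional solutions of infinite energy.

## 1. Introduction

Let $n\ge1$, $0<s<1<p<\infty$, $F(a)=|a|^{p-2}a$, and
$$\mathcal Lu(x,t)=\mathrm{P.V.}\int_{\mathbb R^n}F\big(u(x,t)-u(y,t)\big)K(x,y,t)\,dy .$$
The kernel is measurable, symmetric in $x,y$, and satisfies $\Lambda^{-1}\le |x-y|^{n+sp}K\le\Lambda$.

Interior estimates for these operators are now well developed. Prasad [P] proved an intrinsic parabolic Harnack inequality for $p>2$. Cassanello, De Filippis and Stanko [CDS] reached $p>2n/(n+s)$ for time-independent kernels. We address a more basic question of the associated potential theory: *does a measure determine the solution?*

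### Previous results

- For the local equation $-\Delta_pu=\mu$, Boccardo and Gallouët [BG] constructed solutions as limits of approximations (SOLA). Uniqueness is known for measures that do not charge sets of zero capacity [BGO], for $p=n$ [GIS, DHM], and under a priori assumptions on the difference of two solutions [DMOP]. The general case is a long-standing open problem; see [KMS, §1.1].
- For $\mathcal Lu=\mu$, Kuusi, Mingione and Sire [KMS] proved existence of SOLA and Wolff potential estimates for $p>2-s/n$. Nguyen, Ok and Song [NOS] treated smaller $p$.
- Nonlocal uniqueness results cover linear equations, by duality (e.g. [KPU]), data in the dual of the energy space, and $L^1$ data (see [AABP, TZZ] and their references).
- For $K=|x-y|^{-n-sp}$, Vázquez [V1, V2] constructed the self-similar fundamental solution of the evolution equation. He proved its uniqueness and showed that it attracts integrable solutions of the same mass.

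To my knowledge, uniqueness for general measures was not known for $p\ne2$, even for the model kernel. The exception is the elliptic case $sp>n$, where every measure has finite energy.

### Setting

We treat two cases together.

**(E)** $p>1$, $\Omega$ is a bounded open set, and the kernel and all functions are independent of $t$. Put $I=(0,1)$ and $q=\min(1,p-1)$. A *datum* is a finite signed measure on $\Omega$.

**(P)** $p>2n/(n+s)$ and $\Omega\subset\mathbb R^n$ is any open set. Put $I=(-1,T)$ with $0<T<\infty$, and $q=1$. A *datum* is a finite signed measure on $\Omega\times[0,T)$. Its part on $\{t=0\}$ is the initial value.

*Test functions* belong to $C_c^\infty(\Omega)$ in (E) and to $C_c^\infty(\Omega\times I)$ in (P). Write
$$\delta f=f(x,t)-f(y,t),\qquad d\pi=\tfrac12K\,dx\,dy\,dt\ \text{ on }\mathbb R^{2n}\times I,\qquad \langle\mathcal Lu,\phi\rangle=\int F(\delta u)\,\delta\phi\,d\pi .$$
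Let $T_k(a)=\max(-k,\min(a,k))$. We say that $u\in\mathcal T$ if, for some $M$,
$$\operatorname*{ess\,sup}_{t\in I}\int_{\mathbb R^n}|u|^q\,dx\le M,\qquad \int F(\delta u)\,\delta T_k(u)\,d\pi\le Mk\quad\text{for all }k>0. \tag{1.1}$$
These are the usual a priori bounds for measure data. By (2.3) below, $\mathcal Lu$ is then a distribution.

A *solution with datum $\mu$* is a function $u\in\mathcal T$ that vanishes for $x\notin\Omega$ and for $t<0$, and satisfies $\partial_tu+\mathcal Lu=\mu$ against all test functions.

In (P), we call $u$ *dominated* if $|u|\le Z$ for some $Z\in\mathcal T$ with $\partial_tZ+\mathcal LZ\ge0$ in $\mathcal D'(\Omega\times I)$. A nonnegative solution with nonnegative datum dominates itself.

A datum is *regular* if it is a bounded function with bounded support, plus, in (P), an initial value in $L^1\cap L^2$. Regular data have unique *energy solutions*, recalled in Section 4.

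We write $\mu_i\to\mu$ if three conditions hold:

- the total variations are bounded;
- $\mu_i$ converges to $\mu$ against test functions;
- for every $\epsilon>0$ there is a compact $E\subset\Omega$ with $\sup_i|\mu_i|(\{x\notin E\})\le\epsilon$.

### Results

**Theorem 1.** *In cases (E) and (P), every datum $\mu$ has a solution $u_\mu$, dominated in case (P), with the following properties.*

*(a) For every sequence of regular data $\mu_i\to\mu$, the energy solutions converge to $u_\mu$ in $L^q$ on bounded sets. Thus the SOLA is unique.*

*(b) For arbitrary data, $\mu_i\to\mu$ implies $u_{\mu_i}\to u_\mu$ in the same sense, and $\mu\le\nu$ implies $u_\mu\le u_\nu$. In (P), for a.e. $t>0$,*
$$\|(u_\mu-u_\nu)_+(t)\|_{L^1}\le(\mu-\nu)_+(\Omega\times[0,t]).$$

*(c) Suppose that $\Omega$ is bounded and $|B_r(x)\setminus\Omega|\ge cr^n$ for some $c>0$ and all $x\in\partial\Omega$, $r>0$, as for Lipschitz domains. In (P) we also allow $\Omega=\mathbb R^n$. Then $u_\mu$ is the only solution in (E), and the only dominated solution in (P).*

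Part (c) involves no approximation property and no renormalized formulation. The theorem rests on the following local statement.

**Theorem 2 (Kato inequality).** *Let $u,v\in\mathcal T$, both dominated in case (P), satisfy $\partial_tu+\mathcal Lu=\partial_tv+\mathcal Lv$ against all test functions. Put*
$$w=u-v,\qquad J=F(\delta u)-F(\delta v).$$
*Let $\chi:\mathbb R\to[0,1]$ be Lipschitz and nondecreasing, with $\chi'$ compactly supported, and let $\beta(a)=\int_0^a\chi$. Then for every test function $\zeta\ge0$ we have $J\,\delta(\chi(w)\zeta)\in L^1(\pi)$ and*
$$\int J\,\delta\big(\chi(w)\zeta\big)\,d\pi\le\iint\beta(w)\,\partial_t\zeta\,dx\,dt .$$
*The right side is $0$ in (E). In (P), $I$ may be any bounded open interval.*

**Corollary 3 (Cauchy problem).** *Let $p>2n/(n+s)$, $\Omega=\mathbb R^n$, and let $K$ be defined for all times. For a finite signed measure $\mu_0$ on $\mathbb R^n$, let $u_{\mu_0}$ be the solution from Theorem 1 with initial value $\mu_0$ and no source.*

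*(i) Let $u$ be an energy solution of $\partial_tu+\mathcal Lu=0$ on $(\tau,T)$ for every $\tau>0$. If $\sup_t\|u(t)\|_{L^1}<\infty$ and $u(t)\to\mu_0$ in $\mathcal D'$ as $t\downarrow0$, then $u=u_{\mu_0}$.*

*(ii) If $\mu_0(\mathbb R^n)=\nu_0(\mathbb R^n)$, then $\operatorname*{ess\,lim}_{t\to\infty}\|u_{\mu_0}(t)-u_{\nu_0}(t)\|_{L^1}=0$.*

So for every measurable, time-dependent kernel, the fundamental solution is unique and attracts all these solutions of the same mass.

We consider only zero exterior values. The proof needs $s<1$ and does not settle the problem for the local $p$-Laplacian.

### The idea

Formally, Theorem 2 follows by testing with $\chi(w)\zeta$, which is not admissible. We replace it by a mollification whose scale is chosen point by point, stopping when the local mean of a majorant of $|u|+|v|$ reaches a large level $k$. The bounds (1.1) are critical for this procedure: the error stays bounded as $k\to\infty$, but is not evidently small.

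We therefore run the argument twice. The first pass shows that the dissipation $J\,\delta\chi(w)\ge0$ is locally integrable. For a nonlocal equation, the dissipation sees every pair of points at which $\chi(w)$ differs. Its integrability forces the error in the second pass to tend to zero.

The starting point is Prasad's comparison argument [P, Proposition 5.3], which retains and exploits such cross interactions. Related good terms appear in [CCV] and in the $L^1$ dissipation used in [V1]. The test function is in the spirit of Lipschitz truncation [AF, KL]. The smallness that we prove in (3.6) is analogous to conditions that are assumed in [DMOP].

## 2. Two lemmas

We often suppress $t$. Unless other variables are shown, $\iint$ denotes integration over $\mathbb R^n\times I$. Put $p'=p/(p-1)$. In both cases,
$$\varepsilon_0:=p-1-q+qsp/n>0 .$$
For $0<\sigma\le\min(1,p-1)$ and $\epsilon>0$,
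$$\begin{aligned}|F(a)-F(b)|&\le C(|a|+|b|)^{p-1-\sigma}|a-b|^\sigma,\\ |a-b|^p&\le\epsilon(|a|+|b|)^p+C_\epsilon(F(a)-F(b))(a-b).\end{aligned}\tag{2.1}$$
By homogeneity it suffices to check these on $|a|+|b|=1$. There they follow from the Hölder continuity and strict monotonicity of $F$.

Let $Z(x,t)\ge0$, and let $D(x,y,t)\ge|\delta Z|$ be symmetric in $x,y$. Call $(Z,D)$ a *controlled pair* if, for some $M$,
$$\operatorname*{ess\,sup}_t\int Z^q\,dx\le M,\qquad\int_{\{Z(x),Z(y)\le\ell\}}D^p\,d\pi\le M\ell\quad\text{for all }\ell>0 .$$
If $f_1,\dots,f_m\in\mathcal T$, then $(\sum|f_i|,\sum|\delta f_i|)$ is a controlled pair.

**Lemma 4.** *Let $(Z,D)$ be a controlled pair, $A\ge1$, $k>0$ and $L\ge L_0:=2(2A)^{1/q}$. Let $\rho(x,t)\in(0,\infty)$ be measurable on $\{Z>Lk\}$, with $\operatorname{avg}_{B_{\rho(x,t)}(x)}Z^q(\cdot,t)\le Ak^q$ a.e. on that set. Then*

*(a) $\displaystyle\iint_{\{\ell<Z\le2\ell\}}\rho^{-sp}\le C\ell^{1-p}(k/\ell)^{qsp/n}$ for $\ell\ge Lk$;*

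*(b) $\displaystyle\iint_{\{Z>Lk\}}(Z/k)^q\rho^{-sp}\le Ck^{1-p}L^{-\varepsilon_0}$;*

*(c) $\displaystyle\int_{\{Z(x)>Lk,\ Z(y)\le Z(x)\}}D^{p-1}\log\Big(1+\frac{|x-y|}{\rho(x)}\Big)d\pi\le CL^{-qs/n}$.*

*The constant depends only on $n,s,p,\Lambda,M,A$.*

*Proof.* Let $\ell<Z(x)\le2\ell$ and put $r=(2A(2k/\ell)^q)^{1/n}\rho(x)\le\rho(x)$. Chebyshev's inequality gives $|\{Z>\ell/2\}\cap B_{\rho(x)}(x)|\le\frac12|B_r|$. So $Z\le\ell/2$ on at least half of $B_r(x)$, and
$$\int_{\{Z(y)\le\ell/2\}}D^pK\,dy\ge c\,\ell^pr^{-sp}\ge c\,\ell^p(\ell/k)^{qsp/n}\rho(x)^{-sp}.$$
Integrating in $(x,t)$ proves (a). Summing (a) over $\ell=2^mLk$, $m\ge0$, with weights $(2\ell/k)^q$ proves (b).

Since $0<s<1$, we have $\int\log^p(1+|h|/\rho)|h|^{-n-sp}dh=C\rho^{-sp}$. By Hölder's inequality and (a), the part of the integral in (c) where $\ell<Z(x)\le2\ell$ is at most
$$C\ell^{1/p'}\big(\ell^{1-p}(k/\ell)^{qsp/n}\big)^{1/p}=C(k/\ell)^{qs/n}.$$
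Sum over the same values of $\ell$. ∎

Take $\rho=k=1$ and $A=\max(1,M/|B_1|)$. For large $L$ we obtain
$$\begin{gathered}|\{Z>L\}|\le CL^{1-p-qsp/n},\qquad\iint_{\{Z>L\}}Z^q\le CL^{-\varepsilon_0},\\ \int_{\{\max(Z(x),Z(y))>L\}}D^{p-1}\min(1,|x-y|)\,d\pi\le CL^{-qs/n}.\end{gathered}\tag{2.2}$$
Hölder's inequality on $\{Z(x),Z(y)\le L\}$ then gives
$$D^{p-1}\min(1,|x-y|)\,\mathbf 1_S(x,t)\in L^1(\pi)\qquad\text{whenever }|S|<\infty. \tag{2.3}$$

For a sequence $a=(a_j)$ of functions on $\mathbb R^n\times I$, put
$$\|a\|_{(r)}=\Big(\sum_j2^{jsp}\iint|a_j|^r\Big)^{1/r},\qquad\|a\|=\|a\|_{(p)}.$$
Let $\lambda_j=\min(1,2^j|x-y|)$ and $\mathsf B_j(z)=B_{8\cdot2^{-j}}(z)$. For $f(x,y,t)\ge0$, let $\langle f\rangle_j(z,t)$ be the mean of $f(\cdot,\cdot,t)$ over $\mathsf B_j(z)\times\mathsf B_j(z)$.

**Lemma 5.** *(a) If $r\ge1$ and $\vartheta r>sp$, then $\big\|\sum_j\lambda_j^\vartheta|a_j(x,t)|\big\|_{L^r(\pi)}\le C\|a\|_{(r)}$.*

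*(b) $\|\langle f\rangle\|\le C\|f\|_{L^p(\pi)}$.*

*Proof.* (a) Apply Minkowski's inequality for each fixed $h=y-x$ with $2^{-i}\le|h|<2^{1-i}$. The $r$-th power of the left side is at most
$$C\sum_{i\in\mathbb Z}\Big(\sum_j\kappa_{i-j}\,2^{jsp/r}\|a_j\|_{L^r}\Big)^r,\qquad\kappa_m=2^{msp/r}\min(1,2^{-m})^\vartheta .$$
Since $(\kappa_m)\in\ell^1(\mathbb Z)$, Young's inequality applies.

(b) By Jensen and Fubini, $\iint\langle f\rangle_j^p\le C2^{jn}\int_{\{|x-y|<2^{4-j}\}}f^p\,dx\,dy\,dt$. Multiply by $2^{jsp}$ and sum. ∎

## 3. Proof of Theorem 2

In (E), let $Z=|u|+|v|$. In (P), let $Z=Z_1+Z_2$, where $Z_1,Z_2$ dominate $u,v$. With $D=|\delta u|+|\delta v|+|\delta Z|$, the pair $(Z,D)$ is controlled. Moreover $|w|\le Z$, $|J|\le CD^{p-1}$, and $J$ has the sign of $\delta w$.

We may assume $0\le\zeta\le1$. Fix a neighbourhood $O$ of $\operatorname{supp}\zeta$ with $O\Subset\Omega\times I$. In (E), take instead $O=O'\times I$ with $O'\Subset\Omega$. Let $\mathcal O$ be the set of $(x,y,t)$ with $(x,t)\in O$ or $(y,t)\in O$.

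The level $k$ will be large, and we put
$$\mathcal N_L=\{Z(x)\le Lk,\ Z(y)\le Lk\}.$$
Constants $C$ are independent of $k$ and of the parameters $L,L',N$ below. Constants $C_L$ may also depend on $L$.

### Step 1. A stopping decomposition of $\zeta$

For a convolution kernel $\eta$, write $\eta_j=2^{jn}\eta(2^j\cdot)$. Fix an even probability density $\eta\in C_c^\infty(B_{1/2})$. The infinite convolution $\varphi=\eta_0*\eta_1*\cdots$ is an even probability density in $C_c^\infty(B_1)$. The spatial convolutions $P_j=\varphi_j*$ and $R_j=\eta_j*$ satisfy $P_j=R_jP_{j+1}$.

Fix also an even probability density $\xi\in C_c^\infty(B_3)$ with $\inf_{B_2}\xi>0$. Let $H$ be smooth and nonincreasing, with $H=1$ on $(-\infty,2]$ and $H=0$ on $[3,\infty)$. Put
$$g_j=H\big(\xi_j*(1+Z/k)^q\big),\qquad j_0=\Big\lfloor\frac q{2n}\log_2k\Big\rfloor .$$
We have $\xi_j*(1+Z/k)^q\le1+C2^{jn}k^{-q}$. So for large $k$, $g_j\equiv1$ for all $j\le j_0$. We also take $k$ so large that the spatial $2^{5-j_0}$-neighbourhood of $\operatorname{supp}\zeta$ lies in $O$.

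Set $m_{j_0}=\zeta$. For $j>j_0$ define
$$m_j=\min(R_{j-1}m_{j-1},\,g_j),\qquad\alpha_j=R_{j-1}m_{j-1}-m_j,\qquad G_j=\{R_{j-1}m_{j-1}>0\}.$$
Sums and sequence norms run over $j>j_0$ unless stated otherwise. We have $\alpha_j\ge0$, and telescoping gives
$$\phi:=P_{j_0}\zeta=\sum_{j\le N}P_j\alpha_j+P_Nm_N. \tag{3.1}$$

Let $(z,t)\in G_j$. Following the recursion backwards, for each $j_0\le i<j$ we find $z_i$ with $|z_i-z|<2^{-i}$ and $m_i(z_i,t)>0$. In particular $\mathsf B_j(z)\times\{t\}\subset O$, and $g_i(z_i,t)>0$. For $i<j_0$, the latter holds with $z_i=z$. Hence the mean of $(Z/k)^q$ over $B_{2^{-i}}(z)$ is bounded for every $i<j$. So there is $A=A(n)\ge1$ such that
$$\operatorname{avg}_{B_r(x)}Z^q(\cdot,t)\le Ak^q\qquad\text{if }(z,t)\in G_j\text{ and }r\ge2^{-j}+|x-z|. \tag{3.2}$$

Define $\rho(x,t)=\inf\{r>0:\operatorname{avg}_{B_r(x)}Z^q(\cdot,t)\le Ak^q\}$. For large $k$,
$$\rho\le2^{-j_0},\qquad\rho(x,t)\le2^{-j}+|x-z|\quad\text{if }(z,t)\in G_j. \tag{3.3}$$
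By Lebesgue's theorem, the infimum is positive and attained a.e. on $\{Z>L_0k\}$. Thus Lemma 4 applies with this $\rho$ to $(Z,D)$. In (P) it also applies to $(Z_l,|\delta Z_l|)$ for $l=1,2$.

### Step 2. Oscillation estimates

For $L'\ge L_0$, put
$$\tau_j=\mathbf 1_{G_j}\operatorname{avg}_{\mathsf B_j(z)}\big[(Z/k)^q\mathbf 1_{\{Z>L'k\}}\big].$$
By (3.2), $\tau_j\le A$. By (3.3), a point $x$ contributes to $\tau_j$ only if $2^j\le9/\rho(x)$. Lemma 4(b) therefore gives
$$\|\tau\|^p\le A^{p-1}\sum_j2^{jsp}\iint\tau_j\le C\iint_{\{Z>L'k\}}(Z/k)^q\rho^{-sp}\le Ck^{1-p}(L')^{-\varepsilon_0}.$$

Suppose that $f\ge0$ satisfies $f\le b\,(\max(Z(x),Z(y))/k)^q$ outside $\mathcal N_{L'}$, for a constant $b$. On $G_j$ we then have $\langle f\rangle_j\le\langle f\mathbf 1_{\mathcal N_{L'}\cap\mathcal O}\rangle_j+2b\tau_j$. By Lemma 5(b),
$$\|\mathbf 1_G\langle f\rangle\|\le C\|f\|_{L^p(\mathcal N_{L'}\cap\mathcal O,\pi)}+Cb\,k^{-1/p'}(L')^{-\varepsilon_0/p}. \tag{3.4}$$

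Since $m_{j-1}\le g_{j-1}$ and $H$ is Lipschitz,
$$\alpha_j\le\mathbf 1_{G_j}(R_{j-1}g_{j-1}-g_j)_+\le C\mathbf 1_{G_j}\big\langle|\delta(1+Z/k)^q|\big\rangle_j .$$
Use $|\delta(1+Z/k)^q|\le D/k$ and (3.4) with $b=1$, $L'=L_0$. This gives
$$\|\alpha\|\le Ck^{-1/p'}. \tag{3.5}$$

Now fix $L\ge L_0$. Put $\tilde w=w$ in (P) and $\tilde w=T_{Lk}(w)$ in (E). For large $k$, $\chi(\tilde w)=\chi(w)$. Define
$$w_j=P_j\tilde w,\qquad c_j=\chi(w_j),\qquad\Gamma(a,b)=(a-b)(\chi(a)-\chi(b)),\qquad\Gamma_w=\Gamma(\tilde w(x),\tilde w(y)),$$
and
$$\omega_j(z)=\int\varphi_j(x-z)\,\Gamma(\tilde w(x),w_j(z))\,dx=\frac12\iint\varphi_j(x-z)\varphi_j(y-z)\,\Gamma_w\,dx\,dy .$$
Both expressions equal the covariance of $\tilde w$ and $\chi(\tilde w)$ under the density $\varphi_j(\cdot-z)$. In particular $\omega_j\le C\langle\Gamma_w\rangle_j$.

The critical errors will be controlled by
$$e_k=k^{-1/p}\Big(\|\Gamma_w\|_{L^p(\mathcal N_L\cap\mathcal O,\pi)}+\|\mathbf 1_G\,\omega\|\Big).$$
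We claim that
$$e_k\le C_L,\qquad\text{and}\qquad\lim_{k\to\infty}e_k=0\ \text{ if }\int_{\mathcal O}J\,\delta\chi(w)\,d\pi<\infty. \tag{3.6}$$

For $L'\ge L$, estimate (3.4) applies with $b=2Lk$ to $|\delta\tilde w|$, and hence to $\Gamma_w\le|\delta\tilde w|\le D$. It gives $\|\mathbf 1_G\langle|\delta\tilde w|\rangle\|<\infty$ and
$$e_k\le Ck^{-1/p}\|\Gamma_w\|_{L^p(\mathcal N_{L'}\cap\mathcal O,\pi)}+CL(L')^{-\varepsilon_0/p}.$$
Taking $L'=L$ proves the first claim.

For the second, (2.1) gives
$$\Gamma_w^p\le|\delta w|^p|\delta\chi(w)|\le\epsilon D^p+C_\epsilon|\delta w|\,J\,\delta\chi(w).$$
Therefore
$$\frac1k\int_{\mathcal N_{L'}\cap\mathcal O}\Gamma_w^p\,d\pi\le C\epsilon L'+C_\epsilon\int_{\mathcal O}\min\Big(\frac{|\delta w|}k,2L'\Big)J\,\delta\chi(w)\,d\pi .$$
The last integral tends to zero by dominated convergence. Let $k\to\infty$, then $\epsilon\to0$, then $L'\to\infty$. This proves (3.6).

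### Step 3. The test function

Define
$$\psi_N=\sum_{j\le N}P_j(\alpha_jc_j)+P_N(m_Nc_N).$$
Then $\psi_N(\cdot,t)\in C_c^\infty(\Omega)$, and $0\le\psi_N\le1$ by (3.1). Taking successive differences gives
$$\psi_N=P_{j_0}(\zeta c_{j_0})+\sum_{j\le N}P_jb_j,\qquad b_j=c_jR_{j-1}m_{j-1}-R_{j-1}(m_{j-1}c_{j-1}).$$
Here $|b_j|\le\mathbf 1_{G_j}\min(1,C\langle|\delta\tilde w|\rangle_j)$. So the sequence $b=(b_j)$ has finite norm, and $P_jb_j$ is $C2^j$-Lipschitz in $x$.

Suppose $|x-y|\le\rho(x)/2$ and $P_jb_j$ is nonzero at $x$ or at $y$. Then (3.3) gives $\rho(x)\le2^{1-j}+\rho(x)/2$, that is, $2^j\le4/\rho(x)$. Summing over these $j$, and using $2^{j_0}\le1/\rho$, we find
$$|\delta\psi_N|\le C\min\big(1,|x-y|/\rho(x)\big).$$
By symmetry and Lemma 4(c), the integral of $|J\,\delta\psi_N|$ outside $\mathcal N_L$ is at most $CL^{-qs/n}$.

Write $\Delta_j=\varphi_j(x-z)-\varphi_j(y-z)$ and
$$\mathcal A[a]=\sum_j\int|\Delta_j|\,|a_j(z)|\,dz .$$
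We have $|\Delta_j|\le C2^{jn}\lambda_j$, and $\Delta_j=0$ unless $z$ is within $2^{-j}$ of $x$ or $y$. So Lemma 5(a) yields $\|\mathcal A[a]\|_{L^p(\pi)}\le C\|a\|$. In particular, $|\delta\psi_N|\le|\delta P_{j_0}(\zeta c_{j_0})|+\mathcal A[b]$, and this majorant lies in $L^p(\pi)$.

At Lebesgue points of $\tilde w(\cdot,t)$, we have $\sup_{|z-x|\le2^{-N}}|c_N(z)-\chi(w(x))|\to0$. Hence, almost everywhere,
$$\psi_N\to\psi=\sum_jP_j(\alpha_jc_j)+\Xi\,\chi(w),\qquad\Xi:=\phi-\sum_jP_j\alpha_j\ge0 .$$
Since $J\in L^{p'}(\mathcal N_L,\pi)$, dominated convergence gives
$$\int_{\mathcal N_L}J\,\delta\psi\,d\pi\le\limsup_{N\to\infty}\int J\,\delta\psi_N\,d\pi+CL^{-qs/n}. \tag{3.7}$$

### Step 4. Use of the equation

We claim that
$$\int J\,\delta\psi_N\,d\pi\le\iint\beta(w)\partial_t\zeta+o(1)+C_Le_k+CL^{-qs/n}, \tag{3.8}$$
where $o(1)\to0$ as $k\to\infty$, uniformly in $N$. In (E) the left side is zero, so we consider (P).

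Test the equation for $w$ with $\varphi_j(\cdot-z)$ times a function of $t$. For all $z$ that occur below, $w_j(z,\cdot)$ is then absolutely continuous, with
$$\partial_tw_j(z,t)=-\tfrac12\iint J\,\Delta_jK\,dx\,dy .$$
For fixed $j$, (2.3) bounds this by an integrable function of $t$, uniformly in these $z$.

Put $\beta_j=\beta(w_j)$ and $\gamma_j=R_j\beta_{j+1}-\beta_j$. Jensen's inequality gives $\gamma_j\ge0$. By Fubini's theorem and summation by parts,
$$\begin{aligned}\int J\,\delta\psi_N\,d\pi&=-\sum_{j\le N}\iint\alpha_j\,\partial_t\beta_j-\iint m_N\,\partial_t\beta_N\\&=\iint\beta_{j_0}\partial_t\zeta-\sum_{j=j_0}^{N-1}\iint m_j\,\partial_t\gamma_j .\end{aligned}\tag{3.9}$$

Since $\gamma_j\ge0$, we need only an upper bound for $\partial_tm_j$. This is where domination is used. The supersolution inequalities for $Z_1,Z_2$ give $\partial_t(\xi_j*Z)\ge-f_j$, where
$$f_j(z,t)=\sum_{l=1}^2\iint_{\{Z_l(x)>Z_l(y)\}}|\delta Z_l|^{p-1}\big(\xi_j(x-z)-\xi_j(y-z)\big)_+K\,dx\,dy .$$
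We have $H'\le0$, and $H'=0$ wherever $H=0$. Mollifying in time therefore gives $\partial_tg_j\le Ck^{-1}f_j\mathbf 1_{\{g_j>0\}}$ in distributions.

Mollification also proves the following fact. If bounded functions $a,b$ of $t$ satisfy $a'\le h$ and $b'\le\tilde h$, with $0\le h,\tilde h\in L^1$, then $\min(a,b)'\le h+\tilde h\mathbf 1_{\{b\le a\}}$. By induction, $\partial_tm_j\le h_j$, where
$$h_{j_0}=|\partial_t\zeta|,\qquad h_j=R_{j-1}h_{j-1}+Ck^{-1}f_j\mathbf 1_{G_j}.$$

Telescoping and the convexity of $\beta$ give
$$\sum_{j=i}^{N-1}R_i\cdots R_{j-1}\gamma_j=R_i\cdots R_{N-1}\beta_N-\beta_i\le P_i\beta(w)-\beta(w_i)\le\omega_i .$$
Each $m_j$ has compact support in time, so
$$-\sum_{j=j_0}^{N-1}\iint m_j\,\partial_t\gamma_j\le\sum_{j=j_0}^{N-1}\iint h_j\gamma_j\le\iint|\partial_t\zeta|\,\omega_{j_0}+\frac Ck\sum_i\iint_{G_i}f_i\,\omega_i. \tag{3.10}$$
As $k\to\infty$ we have $j_0\to\infty$. Since $w\in L^1$, it follows that $\beta_{j_0}\to\beta(w)$ and $\omega_{j_0}\to0$ in $L^1$.

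In $f_i$, only points $x\in\mathsf B_i(z)$ contribute. So the last term of (3.10) is at most
$$\frac Ck\sum_{l=1}^2\int_{\{Z_l(x)>Z_l(y)\}}|\delta Z_l|^{p-1}S\,d\pi,\qquad S=\sum_i\lambda_i\operatorname{avg}_{\mathsf B_i(x)}(\omega_i\mathbf 1_{G_i}).$$
By Lemma 5(a), $\|S\|_{L^p(\pi)}\le Ck^{1/p}e_k$. Thus the region $Z_l(x)\le Lk$ contributes at most
$$Ck^{-1}(Lk)^{1/p'}k^{1/p}e_k=C_Le_k .$$

On $G_i$ we have $\omega_i\le2P_iZ\le Ck$, by (3.2). By (3.3), the $i$-th term of $S$ vanishes unless $2^i\le9/\rho(x)$. Hence $S\le Ck\log(1+|x-y|/\rho(x))$. By Lemma 4(c), the region $Z_l(x)>Lk$ contributes at most $CL^{-qs/n}$. This proves (3.8).

### Step 5. The spatial error

The definition of $\psi$ gives
$$\begin{gathered}\delta\psi=\Xi(y)\,\delta\chi(w)+\chi(w(x))\,\delta\phi+E,\\ E=\sum_j\int\Delta_j\,\alpha_j(z)\big(c_j(z)-\chi(w(x))\big)dz .\end{gathered}\tag{3.11}$$
Note that $|E|\le\mathcal A[\alpha]$. Choose $0<\sigma<\min(1,p-1)$ so small that $r=p/(1+\sigma)$ satisfies $\sigma r\le1$ and $(1-\sigma)r>sp$. We claim that
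$$\int_{\mathcal N_L}JE\,d\pi\ge-C_Le_k^\sigma. \tag{3.12}$$

Fix $(x,y,t)\in\mathcal N_L$, so that $\tilde w=w$ at $x$ and $y$. Fix also $j$ and $z$. Let $x^*$ be whichever of $x,y$ has the larger value of $\varphi_j(\cdot-z)$, and let $y^*$ be the other. Put $a=w(x^*)$, $a'=w(y^*)$ and $\bar a=w_j(z)$. Then
$$J\Delta_j\big(c_j(z)-\chi(w(x))\big)\ge J\Delta_j\big(\chi(\bar a)-\chi(a)\big)-|J\Delta_j|\,|\delta\chi(w)| .$$

If nonzero, $J\Delta_j$ has the sign of $a-a'$. So the first term on the right is negative only if $a'$ and $\bar a$ lie on the same side of $a$. In that case, considering which of them is farther from $a$ shows that
$$|a-a'|\,|\chi(\bar a)-\chi(a)|\le\max\big(\Gamma(a,a'),\Gamma(a,\bar a)\big).$$
By (2.1), $|J|\le CD^{p-1-\sigma}|a-a'|^\sigma$. Absolute differences of $\chi$ lie in $[0,1]$, so they are bounded by their $\sigma$-th powers. Hence
$$JE\ge-CD^{p-1-\sigma}\big(\Gamma_w^\sigma\,\mathcal A[\alpha]+Y\big),\qquad Y=\sum_j\int|\Delta_j|\,\alpha_j(z)\,\Gamma(\tilde w(x^*),w_j(z))^\sigma dz .$$

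By the choice of $x^*$, we have $|\Delta_j|\le C(2^{jn}\lambda_j)^{1-\sigma}\varphi_j(x^*-z)^\sigma$. Thus $Y\le C\sum_j\lambda_j^{1-\sigma}(Y_j(x)+Y_j(y))$, where
$$Y_j(x)=2^{jn}\int\Big(2^{-jn}\varphi_j(x-z)\,\Gamma(\tilde w(x),w_j(z))\Big)^\sigma\alpha_j(z)\,dz .$$
The integrand is supported in $|x-z|<2^{-j}$. Apply Jensen's inequality in $z$ with exponent $r>1$, and then in $x$ with exponent $\sigma r\le1$. This gives
$$\iint Y_j^r\le C\iint\alpha_j^r\,\omega_j^{\sigma r}.$$
Since $r+\sigma r=p$, Lemma 5(a) and Hölder's inequality yield $\|Y\|_{L^r(\pi)}\le C\|\alpha\|\,\|\mathbf 1_G\omega\|^\sigma$.

The function $\mathcal A[\alpha]$ vanishes outside $\mathcal O$. So Hölder's inequality and (3.5) give
$$\big\|\Gamma_w^\sigma\mathcal A[\alpha]+Y\big\|_{L^r(\mathcal N_L,\pi)}\le Ck^{-1/p'}(k^{1/p}e_k)^\sigma .$$
The exponent conjugate to $r$ is $p/(p-1-\sigma)$. In that space, $D^{p-1-\sigma}\mathbf 1_{\mathcal N_L}$ has norm at most $C(Lk)^{(p-1-\sigma)/p}$. The powers of $k$ cancel, and (3.12) follows.

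### Step 6. Two passes to the limit

Combining (3.7), (3.8), (3.11) and (3.12), we obtain
$$\int_{\mathcal N_L}\Big[\Xi(y)\,J\,\delta\chi(w)+\chi(w(x))\,J\,\delta\phi\Big]d\pi\le\iint\beta(w)\partial_t\zeta+o(1)+C_L(e_k+e_k^\sigma)+CL^{-qs/n}.$$

Let $k\to\infty$ with $L$ fixed. The sets $\mathcal N_L$ increase to a set of full measure. By (3.5), $\|\sum_jP_j\alpha_j\|_{L^p}\le C\|\alpha\|\to0$, so $\Xi\to\zeta$ a.e. along a sequence. Also $\phi\to\zeta$, and $|\delta\phi|\le C\min(1,|x-y|)\mathbf 1_{\mathcal O}$.

Apply Fatou's lemma to the first term, which is nonnegative. Apply dominated convergence and (2.3) to the second. We get
$$\begin{aligned}\int\zeta(y)\,J\,\delta\chi(w)\,d\pi&+\int\chi(w(x))\,J\,\delta\zeta\,d\pi\\&\le\iint\beta(w)\partial_t\zeta+C_L\limsup_{k\to\infty}(e_k+e_k^\sigma)+CL^{-qs/n}.\end{aligned}\tag{3.13}$$

By the first part of (3.6), the right side is finite. So $\int\zeta(y)J\,\delta\chi(w)\,d\pi<\infty$ for *every* test function $\zeta\ge0$. Choosing one that equals $1$ on $O$, and using symmetry, we find $\int_{\mathcal O}J\,\delta\chi(w)\,d\pi<\infty$.

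Return to the original $\zeta$. The second part of (3.6) now gives $e_k\to0$ for every $L$. The left side of (3.13) equals $\int J\,\delta(\chi(w)\zeta)\,d\pi$. Letting $L\to\infty$ proves Theorem 2. ∎

## 4. Proof of Theorem 1

### Energy solutions and compactness

Let $V$ consist of the functions that vanish a.e. outside $\Omega$, have finite $W^{s,p}(\mathbb R^n)$ seminorm, and lie in $L^p$ in case (E) or in $L^2$ in case (P).

For a regular datum, the standard theory of monotone operators [L, Ch. 2] gives a unique energy solution, for which the equation holds in $V^*$. In (E) it lies in $V$. In (P) it lies in $L^p(0,T;V)\cap C([0,T];L^2)$, with time derivative in $L^{p'}(0,T;V^*)$, and we extend it by zero to $t<0$.

Testing with $T_k(u)$ gives the second bound in (1.1), with $M=\|\mu\|$. Dividing by $k$ and letting $k\to0$ gives the first bound:

- in (P), the time term yields $\|u(t)\|_{L^1}\le\|\mu\|$;
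- in (E), the pairs $x\in\Omega$, $y\notin\Omega$ yield $\int|u|^{p-1}\le C_\Omega\|\mu\|$.

Testing the difference of two equations with $T_k((u-v)_+)/k$ gives, for regular data, the comparison and contraction statements in (b).

**Lemma 6.** *Let $u_i$ vanish outside $\Omega$ and satisfy (1.1) with a common $M$. In (P), assume also that $\partial_tu_i+\mathcal Lu_i$ are measures of uniformly bounded total variation in $\Omega\times I$. Then a subsequence converges a.e., and in $L^q$ on bounded sets, to some $u\in\mathcal T$. Moreover, for every test function $\phi$,*
$$F(\delta u_i)\,\delta\phi\to F(\delta u)\,\delta\phi\quad\text{in }L^1(\pi).$$
*The kernels in the hypotheses may depend on $i$, with $\Lambda$ fixed.*

*Proof.* By (1.1), $\|\delta T_\ell(u_i)\|_{L^p(\pi)}^p\le C\ell$. By (2.2), the functions $|u_i|^q$ are uniformly integrable. In (E), the fractional Rellich theorem applied to the truncations gives a convergent subsequence.

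In (P), let $B\Subset\Omega$ be a ball. For each fixed large $j$, the equation shows that $P_ju_i$ is bounded in $BV(B\times I)$. Here we use that the bound in (2.3) is uniform in $i$. Also, by (2.2),
$$\|u_i-P_ju_i\|_{L^1(B\times I)}\le C\ell^{-\varepsilon_0}+C_B2^{-js}\ell^{1/p}$$
for all large $\ell$. Hence $(u_i)$ is precompact in $L^1(B\times I)$, and a diagonal argument gives the subsequence.

Fatou's lemma gives $u\in\mathcal T$. For fixed $\ell$, the functions $F(\delta T_\ell(u_i))$ are bounded in $L^{p'}(\pi)$ and converge a.e. Their products with $\delta\phi\in L^p(\pi)$ therefore converge in $L^1(\pi)$. By (2.2), removing the truncation costs $O(\ell^{-qs/n})$, uniformly in $i$. ∎

Every datum $\mu$ is a limit of regular data. To construct them, restrict $\mu$ to the sets of a fixed compact exhaustion of $\Omega$ and mollify. In (P), use mollifiers supported in $\{t>0\}$.

By Lemma 6, for any regular data $\mu_i\to\mu$, a subsequence of the energy solutions converges to a solution with datum $\mu$. In (P), this limit is dominated by a subsequential limit of the energy solutions with data $|\mu_i|$.

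### A common reduction

Let $u,v$ be solutions with the same datum, dominated in (P). Define $w$ and $J$ as in Theorem 2. Fix $b>0$ and a nonzero $\chi$ as in that theorem, with $\chi=0$ exactly on $(-\infty,b]$.

In (E), put $\theta=1$. In (P), fix $T'<T$ and choose $\theta\in C_c^\infty(I;[0,1])$ equal to $1$ on $[0,T']$ and nonincreasing on $[0,T)$. Since $\beta\ge0$ and $w=0$ for $t<0$, Theorem 2 gives
$$\int\theta\,J\,\delta(\chi(w)\zeta)\,d\pi\le0\qquad\text{for }0\le\zeta\in C_c^\infty(\Omega). \tag{4.1}$$
By mollification, this also holds for Lipschitz $\zeta\ge0$ with compact support in $\Omega$.

To prove $u=v$, it suffices to show that
$$\int\theta\,J\,\delta\chi(w)\,d\pi=0. \tag{4.2}$$
Indeed, $J\,\delta\chi(w)>0$ wherever $\delta\chi(w)\ne0$. So (4.2) makes $\chi(w(\cdot,t))$ constant for a.e. $t$ with $\theta(t)>0$. The constant is zero, because $\{w(\cdot,t)>b\}$ has finite measure. Since $b$ and $T'$ are arbitrary, $u\le v$. Exchanging $u$ and $v$ gives equality.

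### Proof of (a)

Suppose $u,v$ are a.e. limits of energy solutions $u_i,v_i$ with regular data $\mu_i\to\mu$ and $\nu_i\to\mu$. Define $w_i$ and $J_i$ accordingly.

Let $\zeta\in C_c^\infty(\Omega;[0,1])$. Test the difference of the approximating equations with $\theta\,\chi(w_i)(1-\zeta)$. Since $0\le\beta(a)\le|a|$ and $\theta'\le0$ for $t>0$, we get
$$\int\theta\Big[(1-\zeta(y))\,J_i\,\delta\chi(w_i)-\chi(w_i(x))\,J_i\,\delta\zeta\Big]d\pi\le\int(1-\zeta)\,d(|\mu_i|+|\nu_i|).$$
Pass to the limit, using Fatou's lemma in the first term and Lemma 6 in the second. Adding (4.1) gives
$$\int\theta\,J\,\delta\chi(w)\,d\pi\le\sup_i\int(1-\zeta)\,d(|\mu_i|+|\nu_i|).$$
By the definition of convergence of data, the right side is arbitrarily small for suitable $\zeta$. So (4.2) holds.

Thus all subsequential limits of all approximating sequences coincide. We call this limit $u_\mu$, and (a) follows.

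### Proof of (b)

Comparison and contraction pass to the limit along the mollifications described above, which are linear and preserve order.

Let $\mu_i\to\mu$ be arbitrary data. By (a), we can choose mollifications $\tilde\mu_i$ of $\mu_i$ so fine that $\tilde\mu_i\to\mu$ and $u_{\tilde\mu_i}-u_{\mu_i}\to0$ in $L^q$ on bounded sets. Applying (a) again gives $u_{\mu_i}\to u_\mu$.

### Proof of (c)

We prove (4.2) for any two solutions, dominated in (P). Use the controlled pair $Z=|u|+|v|$, $D=|\delta u|+|\delta v|$.

*The whole space.* Let $\zeta_R(x)=\zeta_1(x/R)$, where $\zeta_1\in C_c^\infty(B_2;[0,1])$ equals $1$ on $B_1$. The set $\{Z>b\}$ has finite measure. So (2.3) and dominated convergence give
$$\int\chi(w(x))\,|J|\,|\delta\zeta_R|\,d\pi\to0\qquad(R\to\infty). \tag{4.3}$$
Now (4.1) and Fatou's lemma give (4.2).

*Bounded domains.* Put $\mathsf d(x)=\operatorname{dist}(x,\Omega^c)$. The density assumption gives $\int_{\Omega^c}K\,dy\ge c\,\mathsf d(x)^{-sp}$ for $x\in\Omega$. Divide the second bound in (1.1) by $k$ and let $k\to0$. This yields
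$$\iint_{\Omega\times I}Z^{p-1}\mathsf d^{-sp}<\infty. \tag{4.4}$$

In (4.1), use
$$\zeta_\epsilon=\min\Big(1,\frac{2\log_+(\mathsf d/\epsilon)}{|\log\epsilon|}\Big),$$
which tends to $\mathbf 1_\Omega$ as $\epsilon\to0$. For a pair $(x,y)$, let $x^*$ now be the point where $Z$ is larger, with ties broken lexicographically. Only pairs with $Z(x^*)>b$ contribute. Call such a pair *far* if $|x-y|\ge\mathsf d(x^*)/2$, and *near* otherwise.

On far pairs, $|J|\le CZ(x^*)^{p-1}$ is $\pi$-integrable by (4.4). So their contribution to (4.1) converges to $\int_{\rm far}\theta J\,\delta\chi(w)\,d\pi$.

On near pairs both points lie in $\Omega$, and
$$J\,\delta(\chi(w)\zeta_\epsilon)\ge\zeta_\epsilon(y)J\,\delta\chi(w)-|J||\delta\zeta_\epsilon|,\qquad|\delta\zeta_\epsilon|\le\frac{C|x-y|}{|\log\epsilon|\max(\mathsf d(x^*),\epsilon)} .$$
Apply Hölder's inequality on each set $\{\ell_m<Z(x^*)\le2\ell_m\}$, where $\ell_m=2^mb$. We obtain
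$$\int_{\rm near}|J||\delta\zeta_\epsilon|\,d\pi\le\frac C{|\log\epsilon|}\sum_{m\ge0}\Big(\ell_m^{p-1}\iint_{\{\ell_m<Z\le2\ell_m\}}\max(\mathsf d,\epsilon)^{-sp}\Big)^{1/p}.$$
By (4.4), the summands are bounded and tend to $0$ as $m\to\infty$, uniformly in $\epsilon$. By (2.2), the $m$-th summand is also at most $C\epsilon^{-s}2^{-mqs/n}$.

Split the sum at $m=(n/q)\log_2(1/\epsilon)$. The first part is $o(|\log\epsilon|)$ and the second is bounded. So the right side tends to zero, and Fatou's lemma gives (4.2). ∎

## 5. Proof of Corollary 3

(i) The functions $u\mathbf 1_{\{t>\tau\}}$ satisfy the hypotheses of Lemma 6 uniformly in $\tau$. So do the energy solutions that start from $|u(\tau)|$ at time $\tau$, and these bound $|u|\mathbf 1_{\{t>\tau\}}$. Letting $\tau\to0$ shows that $u$, extended by zero to $t<0$, is a dominated solution with initial value $\mu_0$. Theorem 1(c) applies.

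(ii) Write $u=u_{\mu_0}$ and $v=u_{\nu_0}$. By Theorem 1(a), they are defined consistently for all $t>0$.

Apply Theorem 2 on $(0,T)$ with test functions $\theta(t)\zeta_R(x)$, where $0\le\theta\in C_c^\infty(0,T)$. By (4.3), $t\mapsto\int\beta(u-v)\,dx$ is essentially nonincreasing. Let $\chi\uparrow\mathbf 1_{(0,\infty)}$, and then exchange $u$ and $v$. This shows that $\|u(t)-v(t)\|_{L^1}$ is essentially nonincreasing.

Put $\kappa=n(p-2)+sp>0$ and
$$u^a(x,t)=a^nu(ax,a^\kappa t),\qquad K^a(x,y,t)=a^{n+sp}K(ax,ay,a^\kappa t).$$
Rescale $v$ and the common majorant $Z=u_{|\mu_0|+|\nu_0|}$ in the same way. On $I=(-1,1)$, the rescaled functions solve the equation with kernel $K^a$ and satisfy (1.1) uniformly. As $a\to\infty$, their initial values converge to multiples of the Dirac mass at the origin. The multiples for $u^a$ and $v^a$ are equal.

Along a sequence, $|x-y|^{n+sp}K^a$ converges weakly-$*$ in $L^\infty$, and $u^a,v^a,Z^a$ converge as in Lemma 6. The strong $L^1$ convergence in that lemma lets us pass to the limit in the equations. The limits of $u^a$ and $v^a$ are dominated solutions with the same kernel and the same datum. By Theorem 1(c) they coincide. Hence $u^a-v^a\to0$ in $L^1$ on bounded sets.

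It remains to control the mass at infinity. Apply Lemma 4(c) with $\rho=R$ and $k=R^{-n}$, and Hölder's inequality on $\{Z^a(x),Z^a(y)\le Lk\}$. This gives
$$\int|\delta Z^a|^{p-1}|\delta\zeta_R|\,d\pi\le CL^{-s/n}+C_LR^{-\kappa/p}.$$
The mass of $Z^a(t)$ is at most its initial mass. Testing its equation with $\zeta_R$ therefore gives, for $a\ge1$ and a.e. $t\in(0,1)$,
$$\int_{|x|>2R}Z^a(x,t)\,dx\le(|\mu_0|+|\nu_0|)(\{|x|\ge R\})+CL^{-s/n}+C_LR^{-\kappa/p}.$$
The right side is small, uniformly in $a$, if we choose first $L$ and then $R$ large.

Thus, along the sequence,
$$a^{-\kappa}\int_0^{a^\kappa}\|u(t)-v(t)\|_{L^1}\,dt=\int_0^1\|u^a(t)-v^a(t)\|_{L^1}\,dt\to0 .$$
Since $\|u(t)-v(t)\|_{L^1}$ is essentially nonincreasing, it tends to zero. ∎
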